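# The number of isotopy and rigid isotopy classes of real algebraic hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $n\ge2$, the nonsingular hypersurfaces of degree $d$ in $\mathbb RP^n$ fall into $\exp(\Theta(d^n))$ isotopy classes and $\exp(\Theta(d^n))$ rigid isotopy classes. This closes the gap between $d^n$ and $d^n\log d$ left by Orevkov and Kharlamov. We also determine the dependence on the dimension: both numbers have logarithm
$$n\binom{n+d}{n}\bigl(\log\min(n,d)+O(1)\bigr),$$
with an absolute implied constant. The upper bound holds for the total Betti number of the complement of the real discriminant.

## 1. Introduction

Let $n,d\ge2$. Two nonsingular real hypersurfaces of degree $d$ in $\mathbb P^n$ are *isotopic* if their real parts are ambient isotopic in $\mathbb RP^n$. They are *rigidly isotopic* if they are joined by a path of nonsingular real hypersurfaces of degree $d$. Let $I(n,d)$ and $D(n,d)$ be the corresponding numbers of classes.

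Isotopy classification is the traditional form of the first part of Hilbert's sixteenth problem. Viro [V] describes its refinement by the position of the real part in the complexification. He constructs the corresponding invariants of surfaces: types, complex orientations, and $Spin$ and $Pin^-$ structures. All of these are preserved by rigid isotopy, so every such refined classification has between $I(n,d)$ and $D(n,d)$ classes. We determine how large these classifications are.

Put
$$N=\binom{n+d}{n},\qquad m=\min(n,d).$$
Let $U_{n,d}\subset\mathbb R^N$ be the set of real forms of degree $d$ in $n+1$ variables with no real singular point. Write $b(\cdot)$ for the sum of the Betti numbers over an arbitrary fixed field, and put $B(n,d)=b(U_{n,d})$. Then
$$I(n,d)\le D(n,d)\le B(n,d).$$
For the second inequality, note that a form in $U_{n,d}$ with a complex singular point has at least two such points. These forms have codimension at least two, so removing them disconnects no component of $U_{n,d}$.

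### Previous results

Orevkov and Kharlamov [OK] studied the growth of $I$ and $D$. For fixed $n$, the known bounds are
$$c_n\,d^n\le\log I(n,d)\le\log D(n,d)\le C_n\,d^n\log d. \tag{1}$$
The upper bound is the Oleinik–Petrovsky–Thom–Milnor bound [M] applied to the discriminant, which has degree $(n+1)(d-1)^n$. Uniformly in $n$, it reads
$$\log D(n,d)\le nN(\log d+O(1)). \tag{2}$$

Isotopy types of plane curves are encoded by trees. This gives $\log I(2,d)\asymp d^2$ [OK], and the constant was improved in [KO]. The encoding does not describe knotted surfaces or rigid isotopy classes. To my knowledge, the gap in (1) has remained open for $D(n,d)$ for every $n\ge2$, and for $I(n,d)$ for every $n\ge3$.

### New results

**Theorem 1.** *For all $n,d\ge2$,*
$$\Bigl(\frac m{2000}\Bigr)^{nN}\le I(n,d)\le D(n,d)\le B(n,d)\le(112\,m)^{nN}. \tag{3}$$
*Moreover,*
$$B(n,d)\le\bigl(87\cdot12^n\,n!\bigr)^N, \tag{4}$$
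*and*
$$I(n,d)\ge2^{N/36^n}\qquad\text{for }d\ge36. \tag{5}$$

**Corollary 2.**

1. *For each fixed $n\ge2$, as $d\to\infty$,*
$$\log I(n,d)\asymp\log D(n,d)\asymp\log B(n,d)\asymp d^n.$$
2. *If $n$ and $d$ both tend to infinity, at arbitrary relative rates, then*
$$\log I(n,d)\sim\log D(n,d)\sim\log B(n,d)\sim n\binom{n+d}{n}\log\min(n,d).$$

Thus (2) is sharp for $d\le n$, up to its $O(1)$ term. Beyond that range, the number of bits per coefficient needed to specify a class stays bounded as $d$ grows. For curves and surfaces, (4) gives
$$D(2,d)\le e^{5.1d^2+O(d)},\qquad D(3,d)\le e^{2.3d^3+O(d^2)}.$$
In particular, the classification of surfaces in $\mathbb RP^3$ together with their complex orientations has $\exp(\Theta(d^3))$ classes.

The upper bounds follow from a general theorem on sets defined by a universal quantifier. Let $X\subset\mathbb R^p$ be the real locus of a smooth closed subvariety $X_{\mathbb C}\subset\mathbb C^p$, defined over $\mathbb R$, of pure dimension $n\ge1$ and degree $\Delta$. Assume that $X$ is compact and nonempty.

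Fix finitely many real polynomial vector fields $\xi_1,\dots,\xi_L$ that are tangent to $X$ and span every $T_xX$. They exist because the tangent sheaf of an affine variety is generated by finitely many global sections. Choose $\kappa\ge0$ so that their degrees are at most $\kappa+1$. For the sphere $S^n$ we have $\Delta=2$, and the rotation fields give $\kappa=0$.

**Theorem 3.** *Let $N\ge1$ be arbitrary. Let $q(a,x)$ be a real polynomial, homogeneous of degree $\delta\ge1$ in $a\in\mathbb R^N$ and of degree at most $\nu$ in $x\in\mathbb R^p$. Put*
$$\Omega=\{a:\ q(a,x)>0\text{ for all }x\in X\},\qquad \Lambda=2\delta\Delta\,(6\nu+2\kappa+10)^n.$$
*Then*
$$b(\Omega)\le(2\delta)^N\sum_{r=0}^N\frac{\Lambda^r}{r!}\le\Bigl(2e\delta\max\{1,\Lambda/N\}\Bigr)^N.$$

This has the form of Warren's bound [W] for $\Lambda$ polynomial conditions of degree $\delta$. An $n$-dimensional continuum of conditions, of degree $\nu$ in the parameter, therefore costs only as much as $O(\nu^n)$ conditions.

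**Corollary 4.**

1. *Fix a smooth real projective variety $Y$ of dimension $n\ge1$ with $\mathbb RY\ne\emptyset$, a projective embedding of $Y$, and $s\ge1$. The transversal intersections in $\mathbb RY$ of $s$ hypersurfaces of degree $d$ have at most $\exp(O(d^n))$ isotopy types.*
2. *For fixed $n\ge2$, the algebraic subsets of $\mathbb RP^n$ defined by any number of equations of degree at most $d$ have at most $\exp(O(d^n))$ homotopy types. Arbitrary singularities are allowed.*

### Method

We retract $\Omega$ onto a closed set and apply Morse theory to a distance function. A critical point is described by $r\le N$ points of $X$ at which the constraint is active. These points are unordered, so the Bézout bound can be divided by $r!$. This division removes the logarithm. It requires the solutions to be isolated, and we achieve this by a perturbation of degree only $O(\nu)$.

The critical points we use are the Karush–Kuhn–Tucker points of semi-infinite optimization. For their generic structure and Morse theory in the smooth category, see [JZ, JJT]. Raffalli [R] studied the related forms that locally maximize the distance to the real discriminant.

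For the lower bound, we build a nest of spheres whose topology gives an address to each of $(cd)^n$ points. We then record at these points the signs of an arbitrary polynomial of degree $d$.

## 2. Proof of Theorem 3

Put $E=3\nu+5$, and let $\mathcal P$ be the space of real polynomials on $\mathbb R^p$ of degree at most $E$. For $0\le r\le N$, let
$$M_r\subset\mathbb R^N\times\mathbb R^r\times X^r$$
be the open set of points $(a,\lambda,x_1,\dots,x_r)$ for which the vectors $\nabla_aq(a,x_i)$ are linearly independent. It has dimension $N+(n+1)r$ if it is nonempty. On $M_r$ the points $x_i$ are distinct.

### 2.1. Interpolation

**Lemma 5.** *Let $(a,\lambda,x_1,\dots,x_r)\in M_r$ and $y\in X\setminus\{x_1,\dots,x_r\}$. Any prescribed 2-jets of functions on $X$ at $x_1,\dots,x_r,y$ are realized by an element of $\mathcal P$.*

*Proof.* Choose $w_i\in\mathbb R^N$ so that the polynomial
$$\varphi_i(x)=\langle w_i,\nabla_aq(a,x)\rangle$$
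equals $1$ at $x_i$ and $0$ at the other $x_j$. It has degree at most $\nu$. Choose affine functions $\ell_i$ with $\ell_i(x_i)=1$ and $\ell_i(y)=0$, and put
$$\psi_i=\varphi_i\ell_i\quad(1\le i\le r),\qquad\psi_0=1-\sum_{i=1}^r\psi_i.$$
Each $\psi_i$ equals $1$ at one of the $r+1$ points and vanishes at the others.

If $\deg P\le2$, then $\psi_i^3P$ has zero 2-jet at those other points. Its 2-jet at the remaining point can be prescribed by choosing $P$. Its degree is at most $3(\nu+1)+2=E$. Sums of such polynomials realize all the prescribed jets. ∎

### 2.2. A generic system

For $c\in\mathbb R^N$ and $h\in\mathcal P$, put
$$f(a)=\tfrac12|a-c|^2,\qquad g(a,x)=q(a,x)-h(x).$$
Write $d_x$ for the differential along $X$. Consider the following system on $M_r$:
$$a-c=\sum_{i=1}^r\lambda_i\nabla_aq(a,x_i),\qquad g(a,x_i)=0,\qquad d_xg(a,x_i)=0\quad(1\le i\le r). \tag{$S_r$}$$
It expresses the vanishing of a section of a vector bundle of rank $N+(n+1)r$.

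**Lemma 6.** *There is a choice of $(c,h)$, with $h>0$ on $X$, such that for every $r$ and every solution of $(S_r)$ in $M_r$:*

- **(G1)** *the solution is nondegenerate, that is, a transversal zero of the section;*
- **(G2)** *the Hessian of $g(a,\cdot)|_X$ is nondegenerate at each $x_i$;*
- **(G3)** *no $y\in X\setminus\{x_1,\dots,x_r\}$ satisfies both $g(a,y)=0$ and $d_xg(a,y)=0$.*

*Proof.* Fix a point of $M_r$ and a point $y$ distinct from the $x_i$. By varying $c$, we can give the vector $a-c-\sum\lambda_i\nabla_aq(a,x_i)$ any value. By Lemma 5, varying $h$ independently gives $g(a,\cdot)$ any 2-jets at $x_1,\dots,x_r,y$. The dependence on $(c,h)$ is affine, so it is a submersion.

The parametric transversality theorem now gives (G1) for almost every $(c,h)$.

A failure of (G2) adds to $(S_r)$ the condition that one Hessian be degenerate. Stratified by the rank of that Hessian, the combined condition has codimension at least $\dim M_r+1$. It therefore has no solutions for almost every $(c,h)$.

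A failure of (G3) adds $n$ unknowns, the coordinates of $y$, and $n+1$ independent conditions. It too has no solutions for almost every $(c,h)$.

Choose such a pair $(c,h)$ with $h$ close to the constant $1$. ∎

Fix this choice from now on.

**Lemma 7.** *The system $(S_r)$ has at most $(2\delta)^N\Lambda^r$ solutions in $M_r$.*

*Proof.* Take any finite set of solutions. Choose $n$ constant linear combinations $v_1,\dots,v_n$ of the fields $\xi_l$ that form a basis of $T_xX$ at every point $x$ occurring in these solutions. Replace the equation $d_xg(a,x_i)=0$ by the $n$ equations $(v_jg)(a,x_i)=0$.

We obtain $N+r+nr$ polynomial equations on $\mathbb C^{N+r}\times X_{\mathbb C}^r$. Each has degree at most $\delta$ in $(a,\lambda)$ and total degree at most $E+\kappa$ in $(x_1,\dots,x_r)$. By (G1), the chosen solutions are isolated complex solutions.

The closure of $X_{\mathbb C}^r$ in $\mathbb P^{pr}$ has dimension $nr$ and degree at most $\Delta^r$. Embed its product with $\mathbb P^{N+r}$ by forms of bidegree $(\delta,E+\kappa)$. Our equations become hyperplane sections. By Bézout's inequality [F, §12.3], the number of isolated solutions is at most the degree of the embedded product. This degree is at most
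$$\binom{N+r+nr}{nr}\delta^{N+r}(E+\kappa)^{nr}\Delta^r\le(2\delta)^{N+r}(2E+2\kappa)^{nr}\Delta^r=(2\delta)^N\Lambda^r.\qquad∎$$

### 2.3. Critical points

Let
$$K=\{a:\ g(a,x)\ge0\text{ for all }x\in X\}.$$
This is a closed semialgebraic set. The function $\mu(a)=\min_{x\in X}q(a,x)/h(x)$ is continuous and positively homogeneous of degree $\delta$. We have $\Omega=\{\mu>0\}$ and $K=\{\mu\ge1\}$. Scaling along rays therefore deformation retracts $\Omega$ onto $K$.

For $a\in K$, define the *active set*
$$A(a)=\{x\in X:\ g(a,x)=0\}.$$
Let $C(a)$ be the convex cone generated by the vectors $\nabla_aq(a,x)$ with $x\in A(a)$. If $A(a)$ is empty, put $C(a)=\{0\}$. Call $a\in K$ *critical* if $a-c\in C(a)$, and let $\Sigma$ be the set of critical points.

Let $a\in\Sigma$. By Carathéodory's theorem for cones,
$$a-c=\sum_{i=1}^r\lambda_i\nabla_aq(a,x_i),\qquad\lambda_i>0,\quad x_i\in A(a), \tag{6}$$
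with linearly independent gradients. Each $x_i$ is a minimum point of $g(a,\cdot)$ on $X$, so $(a,\lambda,x_1,\dots,x_r)$ solves $(S_r)$.

Permuting the pairs $(\lambda_i,x_i)$ gives $r!$ distinct solutions with the same $a$. Lemma 7 therefore yields
$$|\Sigma|\le(2\delta)^N\sum_{r=0}^N\frac{\Lambda^r}{r!}. \tag{7}$$

It remains to prove that $b(K)\le|\Sigma|$. Write
$$K_{\le t}=K\cap\{f\le t\},\qquad K_{<t}=K\cap\{f<t\},\qquad\Sigma_t=\Sigma\cap\{f=t\}.$$

**Lemma 8.** *For every $t$, the inclusion $K_{<t}\subset K_{\le t}\setminus\Sigma_t$ is a homotopy equivalence.*

*Proof.* For $a\in K$ and $x\in A(a)$, Euler's identity gives
$$\langle a,\nabla_aq(a,x)\rangle=\delta h(x)>0. \tag{8}$$
Thus $C(a)$ is generated by a compact subset of an open half-space, so it is closed.

If $a$ is not critical, separation gives a vector $v$ with $\langle v,a-c\rangle<0$ and $\langle v,C(a)\rangle\ge0$. Adding a small positive multiple of $a$ and using (8), we obtain
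$$\langle v,a-c\rangle<0,\qquad\langle v,\nabla_aq(a,x)\rangle>0\quad\text{for all }x\in A(a). \tag{9}$$
By compactness of $X$, the same $v$ satisfies (9) at all nearby points of $K$. No vector satisfies (9) at a critical point.

Take a countable sum of these constant vectors multiplied by sufficiently small nonnegative bump functions. This gives a smooth bounded vector field on $\mathbb R^N$ that vanishes on $\Sigma$ and satisfies (9) on $K\setminus\Sigma$.

Its forward flow preserves $K$. Indeed, a trajectory through $a\in K\setminus\Sigma$ stays in $K$ for a short time, because $g(\cdot,x)$ increases for $x$ near $A(a)$ and is bounded away from zero for the other $x$. Points of $\Sigma$ are fixed, and $K$ is closed.

A nonconstant trajectory in $K$ never reaches $\Sigma$, and $f$ strictly decreases along it. So the flow preserves both sets in the statement, and its time-one map sends the larger into the smaller. ∎

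**Lemma 9.** *If $a\in\Sigma_t$, then $b(K_{\le t},K_{\le t}\setminus\{a\})=1$.*

*Proof.* Use the representation (6). By (G3), $A(a)=\{x_1,\dots,x_r\}$. By (G2), each $x_i$ is a nondegenerate minimum of $g(a,\cdot)$. It therefore continues to a smooth family $x_i(a')$ of local minima of $g(a',\cdot)$ for $a'$ near $a$.

Put $g_i(a')=g(a',x_i(a'))$. Near $a$ we have
$$K=\{g_1\ge0,\dots,g_r\ge0\},\qquad\nabla g_i(a')=\nabla_aq(a',x_i(a')),$$
and these gradients are independent.

Eliminating the $x_i$ from $(S_r)$ leaves the Lagrange system
$$\nabla f=\sum\lambda_i\nabla g_i,\qquad g_1=\dots=g_r=0.$$
By (G1), its Jacobian is invertible. This Jacobian is the bordered Hessian, so $a$ is a nondegenerate critical point of the restriction of $f$ to $\{g_1=\dots=g_r=0\}$.

By the Morse lemma, there are coordinates $(u,z_+,z_-)$ centred at $a$, with $u_i=g_i$, in which
$$f(0,z_+,z_-)=t+|z_+|^2-|z_-|^2.$$
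At $a$ we have $\partial f/\partial u_i=\lambda_i>0$. Take a small coordinate box in which all these derivatives remain positive, and let $W$ be its intersection with $K_{\le t}$. Every point of $W\setminus\{a\}$ has $z_-\ne0$.

Shrink $u$ linearly to zero, and then shrink $z_+$ to zero. This deformation retracts $(W,W\setminus\{a\})$ onto a pair consisting of a ball in the $z_-$-space and the same ball without its centre. The homology of that pair has total dimension one, also when the ball is a point. Excision finishes the proof. ∎

### 2.4. End of the proof

The function $f|_K$ is proper, bounded below and semialgebraic. By Hardt's triviality theorem and the triangulability of semialgebraic functions on compact sets [C], there are numbers $t_1<\dots<t_s<t_{s+1}=\infty$ such that $K_{<t_1}=\emptyset$ and each $K_{<t_{j+1}}$ deformation retracts onto $K_{\le t_j}$.

The exact sequences of pairs, Lemmas 8 and 9, and excision give
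$$b(\Omega)=b(K)\le\sum_jb(K_{\le t_j},K_{<t_j})=\sum_jb(K_{\le t_j},K_{\le t_j}\setminus\Sigma_{t_j})\le|\Sigma|.$$
With (7), this proves the first inequality of Theorem 3.

For the second, put $\tau=\max\{1,\Lambda/N\}$. Then
$$\sum_{r\le N}\frac{\Lambda^r}{r!}\le\tau^N\sum_{r\le N}\frac{N^r}{r!}\le(e\tau)^N.\qquad∎$$

## 3. Upper bounds for hypersurfaces

**Proof of the upper bounds in Theorem 1.** Apply Theorem 3 to
$$X=S^n,\qquad q(F,x)=|\nabla F(x)|^2,$$
where $F$ ranges over the forms of degree $d$. Then $\Omega=U_{n,d}$, $\delta=\Delta=2$, $\kappa=0$ and $\nu=2d-2$. Hence $\Lambda\le8(12d)^n$. Since $N\le(d+1)^n$ and $32e<87$, we obtain
$$B(n,d)\le\Bigl(87\cdot12^n\,\frac{d^n}{N}\Bigr)^N.$$
The inequality $N\ge d^n/n!$ gives (4).

Also $d^n/N\le\min(n!,d^n)\le m^n$, and $87\cdot12^n\le112^n$ for $n\ge2$. This gives the upper bound in (3). ∎

**Proof of Corollary 4.** (1) Let $X_{\mathbb C}$ be the intersection of the affine cone over $Y$ with $\{\sum x_i^2=1\}$. It is an unramified double cover of an open subset of $Y$, so it is smooth. Its real locus $X$ is a compact double cover of $\mathbb RY$.

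Let $F_1,\dots,F_s$ range over a vector space of representatives of the degree $d$ forms modulo the ideal of $Y$. The number of coefficients is $O(d^n)$. Put
$$q=\Bigl(\sum_iF_i^2\Bigr)^s+\sum_J\det{}_J(\xi_lF_i)^2,$$
where the second sum runs over all $s\times s$ minors of the matrix $(\xi_lF_i)$. This polynomial is homogeneous of degree $2s$ in the coefficients and has degree $O(d)$ in $x$. It is positive on $X$ exactly when the differentials of the $F_i$ are independent at every common real zero.

By Theorem 3, the set of such tuples has total Betti number at most $(4s)^{O(d^n)}e^{\Lambda}=\exp(O(d^n))$. The isotopy type of the zero set is constant on each component.

(2) If $Z$ is defined by forms $P_i$ of degrees $d_i\le d$, put
$$F=\sum_i|x|^{2(d-d_i)}P_i^2,\qquad G=F-\varepsilon|x|^{2d}.$$
For small $\varepsilon>0$, the form $G$ lies in $U_{n,2d}$, and $\{G\le0\}\subset\mathbb RP^n$ deformation retracts onto $Z$. The diffeomorphism type of $\{G\le0\}$ depends only on the component of $U_{n,2d}$ containing $G$. So there are at most $B(n,2d)$ homotopy types. ∎

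## 4. The lower bound

Assume $d\ge36$. Choose $k=2^t\ge2$ with
$$d/36<k\le d/18,$$
and put
$$M=k^n,\qquad\rho=\#\{\alpha\in\{0,\dots,k-1\}^n:\ \alpha_1+\dots+\alpha_n\le d\}.$$

**Proposition 10.** *The number of homeomorphism types of pairs $(\mathbb RP^n,\mathbb RZ)$, where $Z$ is a nonsingular hypersurface of degree $d$, is at least*
$$2\sum_{i=0}^{\rho-1}\binom{M-1}{i}\ \ge\ \max\Bigl\{2^\rho,\binom M{\rho-1}\Bigr\}.$$

We work in the chart $\mathbb R^n=\{x_0=1\}$ and use the following standard consequence of the implicit function theorem and the Morse lemma with parameters.

**Small perturbations.** *Suppose that the zero set of a form $H$ in $\mathbb RP^n$ is the disjoint union of a compact regular hypersurface and finitely many nondegenerate local extrema of $H$ in $\mathbb R^n$. Let $G$ be a form of the same degree that is nonzero at these extrema. Then, for small $\varepsilon>0$, the real zero set of $H-\varepsilon G$ is regular. It consists of a small displacement of the hypersurface and one small sphere around each extremum at which $G$ has the sign that $H$ takes nearby.*

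### 4.1. A nest of spheres with addresses

For $y\in\{0,1,2,3\}^n$, put $[y]=\sum_{i=1}^n4^{i-1}y_i$. This is a bijection onto $\{0,\dots,4^n-1\}$. Let
$$\sigma=[(1,\dots,1)]=(4^n-1)/3,$$
which is an odd integer.

We construct balls of levels $1,\dots,t+1$, some of which are called *active*, together with numbers $\eta_j>0$ and sets
$$C_j=\{\eta_1b_1+\dots+\eta_jb_j:\ b_l\in\{0,1\}\}\subset\mathbb R$$
of cardinality $2^j$. For $0\le j\le t$ there will be exactly one active ball of level $j$ around each point of $C_j^n$.

For $c\in C_j$, let $\beta_j(c)$ be its last digit $b_j$. Apply $\beta_j$ coordinatewise to points of $C_j^n$. To start, put $C_0=\{0\}$ and $\beta_0=0$, and regard $\mathbb R^n$ as the active ball of level $0$.

Suppose that level $j-1$ has been constructed, where $1\le j\le t+1$. Choose $\eta_j$ so small that:

- the intervals $c+\eta_j[-1,3]$, for $c\in C_{j-1}$, are disjoint;
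- for each $z\in C_{j-1}^n$, the cube $z+\eta_j[-1,3]^n$ lies in the interior of the active ball of level $j-1$ around $z$.

The set $T_j=C_{j-1}+\eta_j\{0,1,2,3\}$ has $2^{j+1}$ elements. Let $p_j$ be the monic polynomial with these simple roots. Let $u_j$ be the polynomial of degree less than $2^{j+1}$ satisfying
$$u_j(c+\eta_jy)=1+2\beta_{j-1}(c)-y\qquad(c\in C_{j-1},\ y=0,1,2,3).$$
Put
$$G_j(x)=\frac12+\sum_{i=1}^n4^{i-1}u_j(x_i),\qquad A_j(x)=\sum_{i=1}^np_j(x_i)^2-\varepsilon_jG_j(x).$$

The sum of squares vanishes in $\mathbb RP^n$ exactly on $T_j^n$, where it has nondegenerate minima. At these points,
$$G_j(z+\eta_jy)=\tfrac12+\sigma+2[\beta_{j-1}(z)]-[y].$$
For small $\varepsilon_j>0$, the real zero set of $A_j$ therefore consists of small disjoint spheres around the points
$$z+\eta_jy\qquad\text{with }z\in C_{j-1}^n\text{ and }[y]\le\sigma+2[\beta_{j-1}(z)].$$
The balls they bound are the balls of level $j$. We take $\varepsilon_j$ so small that each of them lies in the interior of the corresponding active ball of level $j-1$ and misses all the points $z-\eta_j(1,\dots,1)$.

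Every $y\in\{0,1\}^n$ occurs in this list, since then $[y]\le\sigma$. For $j\le t$, the balls with $y\in\{0,1\}^n$ are declared active. This completes the induction.

Since $\sigma+2[\beta]\le4^n-1$ for $\beta\in\{0,1\}^n$, the construction has the following property.

> **(∗)** For $0\le j\le t$, the active ball of level $j$ around $z$ contains exactly $\sigma+1+2[\beta_j(z)]$ balls of level $j+1$. This number is positive and even, and it determines $\beta_j(z)$. The other balls contain no smaller balls.

Let $A$ be the product of the homogenizations of $A_1,\dots,A_{t+1}$. Its real zero set is regular, because all the spheres are disjoint. Its degree is
$$\sum_{j=1}^{t+1}2^{j+2}=16k-8.$$

Finally, the grid
$$\Gamma_0=(C_t-\eta_{t+1})^n$$
has exactly one point in the interior of each of the $M$ active balls of level $t$. It misses all balls of level $t+1$.

### 4.2. Sign patterns on a generic grid

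The grid $\Gamma_0$ is the transversal intersection in $\mathbb CP^n$ of $n$ hypersurfaces of degree $k$, each a union of parallel hyperplanes. Perturb their equations to generic nearby real forms $P_1,\dots,P_n$. The common zero set $\Gamma$ still consists of $M$ simple real points, in the same regions of the complement of $\{A=0\}$.

The Hilbert series of this complete intersection is $(1-T^k)^n/(1-T)^{n+1}$. So $\Gamma$ imposes exactly $\rho$ conditions on forms of degree $d$.

We use Harris's uniform position theorem [ACGH, Ch. III, §1]: *given an irreducible nondegenerate complex projective curve and a linear system on it, any two subsets of equal cardinality in a general hyperplane section impose the same number of conditions on that system.*

Apply it to the smooth irreducible curve $P_1=\dots=P_{n-1}=0$, embedded by forms of degree $k$, and to the system cut out by forms of degree $d$. A nonempty Zariski open condition on $P_n$ can be met in any real open set of forms. We may therefore assume that every $\rho$ points of $\Gamma$ impose independent conditions on forms of degree $d$.

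Evaluation at the points of $\Gamma$ thus defines $M$ hyperplanes through the origin, in general position, in a real vector space of dimension $\rho$. By Schläfli's formula (see [Co]), such an arrangement has
$$2\sum_{i=0}^{\rho-1}\binom{M-1}{i} \tag{10}$$
open regions. This is the number of sign vectors $(\operatorname{sign}G(z))_{z\in\Gamma}$ of forms $G$ of degree $d$ that vanish nowhere on $\Gamma$. It is at least $2^\rho$ by independence, and at least $\binom M{\rho-1}$ by Pascal's rule.

### 4.3. Proof of Proposition 10

The form $A\sum P_i^2$ has degree $18k-8\le d$. Let $R$ be the form of degree $d-18k+8$ that is a power of $\sum_{i=0}^nx_i^2$ when $d$ is even, and $x_0$ times such a power when $d$ is odd. For each sign vector counted in (10), choose a form $G$ realizing it and put
$$F=RA\,(P_1^2+\dots+P_n^2)-\varepsilon G,\qquad0<\varepsilon\ll1.$$

The real zero set of $F$ is regular. It consists of:

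- a small displacement of the nest $\{A=0\}$;
- a small displacement of the hyperplane at infinity, if $d$ is odd;
- one extra small sphere around each $z\in\Gamma$ with $G(z)R(z)A(z)>0$.

A further small perturbation makes the complex hypersurface nonsingular without changing this picture.

We show that the topology of the pair determines the sign vector. Form the tree whose vertices are the components of $\mathbb RP^n\setminus\{F=0\}$ and whose edges are the two-sided components of $\{F=0\}$. Its root is the unique region whose closure contains a loop that is noncontractible in $\mathbb RP^n$. This rooted tree is a homeomorphism invariant of the pair.

By (∗), the active balls correspond exactly to the vertices that have children. The vertex of an active ball of level $j$ around $z$ satisfies
$$\Bigl\lfloor\frac{\text{number of children}}2\Bigr\rfloor=\frac{\sigma+1}2+[\beta_j(z)].$$
Reading these numbers along the path from the root recovers all the digits of the centre of an active ball of level $t$. The tree therefore identifies each of these $M$ balls.

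Such a ball has an odd number of children exactly when its extra sphere is present. Hence different sign vectors give nonisomorphic rooted trees, and so nonhomeomorphic pairs. ∎

### 4.4. Proof of the lower bounds in Theorem 1

Count only the exponents with $|\alpha|\le k-1$ in the definition of $\rho$. Since $d+1\le36k$,
$$\frac\rho N\ge\prod_{i=1}^n\frac{k-1+i}{d+i}\ge\Bigl(\frac k{d+1}\Bigr)^n\ge36^{-n}.$$
With Proposition 10, this proves (5).

The lower bound in (3) is trivial if $m\le2000$, so assume $m>2000$. Put $w=nd/(n+d)$. Then $m/2\le w\le m$. From $N\le(e(n+d)/n)^n$ we obtain
$$\frac MN\ge\Bigl(\frac w{36e}\Bigr)^n\ge\Bigl(\frac m{200}\Bigr)^n. \tag{11}$$

An exponent with $|\alpha|\le d$ that is not counted by $\rho$ has some $\alpha_i\ge k$. Therefore
$$\frac{N-\rho}N\le\frac nN\binom{n+d-k}{n}=n\prod_{j=0}^{k-1}\frac{d-j}{n+d-j}\le w\Bigl(1-\frac n{n+d}\Bigr)^{k-1}\le we^{-w/72}.$$
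The last step uses $k-1\ge k/2>d/72$. It follows that
$$\rho-1\ge(1-\theta)N,\qquad\text{where }\theta=me^{-m/144}+\frac1m.$$
For $m>2000$ we have $\theta\log m<1$.

Now use Proposition 10, inequality (11), and the bound $\binom Mr\ge(M/r)^r$ with $r=\rho-1\le N$:
$$I(n,d)\ge\Bigl(\frac MN\Bigr)^{\rho-1}\ge\Bigl(\frac m{200}\Bigr)^{(1-\theta)nN}\ge\Bigl(\frac m{200e}\Bigr)^{nN}\ge\Bigl(\frac m{2000}\Bigr)^{nN}.$$
This proves Theorem 1.

Part 1 of Corollary 2 follows from (4), (5) and $N\sim d^n/n!$. Part 2 follows from (3). ∎

## 5. What remains open

For fixed $n$, Theorem 1 shows that the lower and upper limits of $d^{-n}\log I(n,d)$ and $d^{-n}\log D(n,d)$ are positive and finite. As functions of $n$, all four are
$$\frac{\log n+O(1)}{(n-1)!}.$$
We do not prove that the limits exist. Nor do we decide whether $\log I(n,d)\sim\log D(n,d)$ for fixed $n$, although this equivalence holds when $n$ and $d$ both grow.
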